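\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\Broyd}{\mathrm{Broyd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\adj}{\operatorname{adj}}

\title{The worst-case rate of superlinear convergence\\ of classical quasi-Newton methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known non-asymptotic bounds for the DFP and BFGS methods have the form $(K/k)^{k/2}$, where $k$ counts the iterations. We show that the true rate is much faster, and we determine it. Let any method from the convex Broyden class be started, with unit steps, near the minimizer of a smooth strongly convex function of $n\ge2$ variables with condition number $\kappa$. Then $k\ge K$ iterations multiply the residual by at most $2^{-(k-K)^2/(2(n-1))}$. The delay $K$ is $O(n\ln(2\kappa)+\ln k)$ for BFGS and $O(n\kappa+\ln k)$ for the whole class. Quadratic examples show that the coefficient $\frac1{2(n-1)}$ is exact in every dimension and for every fixed member of the class. They also show that the terms $n\ln\kappa$ for BFGS and $n\kappa$ for DFP are of the right order.
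\end{abstract}

\section{Introduction}

\textbf{Motivation.} This paper is about the speed of the DFP and BFGS methods, and of the convex Broyden class that connects them (see \cite[Chapter~6]{NW} for background). Their local superlinear convergence has been known since the work of Broyden, Dennis and Mor\'e \cite{BDM,DM}. The first explicit rates are due to Rodomanov and Nesterov \cite{RN}. They bounded the residual after $k$ iterations by
\begin{equation}\label{old}
(K/k)^{k/2},
\end{equation}
with $K$ of order $n\kappa$ for BFGS and $n\kappa^2$ for DFP, where $n$ is the dimension and $\kappa$ is the condition number. In \cite{RNnew}, they reduced these values to $n\ln\kappa$ and $n\kappa\ln\kappa$. Jin and Mokhtari \cite{JM} obtained \eqref{old} with a dimension-free $K$ when the initial Hessian approximation is accurate. Global bounds for BFGS with line search were proved in \cite{JJMexact,JJMwolfe,Rod}. In all these results, the exponent grows like $k\ln k$.

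An exponent of order $k^2$ is available for modified methods, which update the matrix along greedy or random directions \cite{RNgreedy,LYZ,JKRM}. To our knowledge, no such bound has been proved for the classical methods. On the negative side, Powell \cite{Powell} described their slow initial phase on quadratic functions of two variables. The examples in \cite{Yuan,LLW,XH} concern exact line search, and they limit the ratios of nearby errors rather than the error after $k$ iterations.

We prove that, under the assumptions of \cite{RN}, the estimate \eqref{old} can be replaced by
\begin{equation}\label{new}
2^{-\frac{(k-K)^2}{2(n-1)}},\qquad k\ge K.
\end{equation}
Here $K=O(n\ln(2\kappa)+\ln k)$ for BFGS, and $K=O(n\kappa+\ln k)$ for every method in the class, including DFP. For quadratic functions, the term $\ln k$ is absent. We also prove a lower bound of the same form. Thus the worst-case residual of each fixed member of the class is $2^{-(1+o(1))k^2/(2(n-1))}$ as $k\to\infty$.

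Our proof builds on the log-determinant potentials of \cite{BN,RN,RNnew}. Those works estimate the progress of one update along an arbitrary direction. We use the fact that each classical direction is determined by the previous one. As a result, \emph{two consecutive} updates divide a regularized determinant of the error matrix by almost $4$, as long as the error along the step is small but well above the regularization level. The bound \eqref{new} follows by integrating over all levels.

\medskip\noindent\textbf{Contents.} Section~\ref{sec-broyd} introduces the potentials and proves the two-step inequality. Section~\ref{sec-quad} applies it to quadratic functions, and Section~\ref{sec-gen} to general functions. The lower bound is proved in Section~\ref{sec-low}. In Section~\ref{sec-disc}, we compare our rates with earlier ones and list what remains open. Two lemmas on scalar sequences are proved in Section~\ref{sec-app}.

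\medskip\noindent\textbf{Notation.} We work in $\R^n$ with $n\ge2$, and put $d=n-1$. The Euclidean norm is $|\cdot|$. For a symmetric matrix $A\succ0$, let $\|h\|_A=(h^TAh)^{1/2}$ and $\|s\|_A^*=(s^TA^{-1}s)^{1/2}$. When $A=\nabla^2f(x)$, we write $\|\cdot\|_x$ and $\|\cdot\|_x^*$. We abbreviate $F-zI$ to $F-z$, and $\im$ is the imaginary unit. The letters $c$ and $C$ denote positive constants whose values may change from line to line. In Section~\ref{sec-broyd}, they depend only on the parameter $\xi$. Elsewhere they are absolute, unless stated otherwise.

\section{Convex Broyden class}\label{sec-broyd}

For $A,G\succ0$, $u\ne0$ and $\phi\in[0,1]$, the update of $G$ towards $A$ along $u$ is
\[
G_+=\Broyd_\phi(A,G,u)=G-\frac{Guu^TG}{u^TGu}+\frac{Auu^TA}{u^TAu}+\phi\,(u^TGu)\,ss^T,
\qquad s=\frac{Au}{u^TAu}-\frac{Gu}{u^TGu}.
\]
The values $\phi=0$ and $\phi=1$ give BFGS and DFP. We need the following known fact.

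\begin{lemma}[{\cite{Fletcher}, \cite[Lemma~2.1]{RN}}]\label{lm-eig}
If $\xi^{-1}A\preceq G\preceq\eta A$ with $\xi,\eta\ge1$, then $\xi^{-1}A\preceq G_+\preceq\eta A$.
\end{lemma}

Throughout this section, we assume that $G\succeq\xi^{-1}A$ with $\xi\ge1$. The update commutes with linear changes of variables and does not depend on the length of $u$. So we choose coordinates in which $A=I$, and scale $u$ to be the first basis vector. Then
\begin{equation}\label{block}
F:=G-I=\begin{pmatrix}a&b^T\\ b&D\end{pmatrix},\qquad
F_+:=G_+-I=\begin{pmatrix}0&0\\0&D_+\end{pmatrix},\qquad
D_+=D-\frac{1-\phi}{\alpha}\,bb^T,
\end{equation}
where $\alpha=1+a\ge1/\xi$. Let $y_j$ be the eigenvalues of $F$, and let $p_j$ be the squared coordinates of $u$ in an orthonormal eigenbasis. Thus $\sum p_j=1$ and $\sum p_jy_j=a$.

We measure the error along $u$ as in \cite{RNnew}, by $\nu=\|(G-A)u\|_G^*/\|u\|_A$. With $\beta=u^TG^{-1}u$,
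\begin{equation}\label{nu}
\nu^2=\sum_j\frac{p_jy_j^2}{1+y_j}=\alpha+\beta-2,\qquad \alpha\le2+\nu^2,\qquad a^2\le\alpha\nu^2.
\end{equation}
Also following \cite{RNnew}, define $\tau\in[0,1]$ by $\phi=\tau/(\tau+(1-\tau)\alpha\beta)$. Then $\tau=0$ for BFGS and $\tau=1$ for DFP. Put
\begin{equation}\label{chi}
\chi(y)=1+\frac{(1-\phi)(y-a)}{\alpha}=\phi+\frac{(1-\phi)(1+y)}{\alpha}
=\frac{\tau+(1-\tau)\beta(1+y)}{\tau+(1-\tau)\alpha\beta}.
\end{equation}
The numbers $\pi_j=p_j\chi(y_j)$ are nonnegative and sum to $1$. The effect of the update on the spectrum is described by the functions
\[
m(z)=\sum_j\frac{\pi_j}{y_j-z},\qquad \bar m(z)=\sum_j\frac{p_j}{y_j-z}.
\]
The next lemma is a version of the standard secular equation \cite{Golub}.

\begin{lemma}\label{lm-det}
As rational functions of $z$,
\begin{gather}
\frac{\det(D_+-z)}{\det(F-z)}=m(z)=\bar m(z)-\frac{1-\phi}{\alpha}\bigl[(a-z)\bar m(z)-1\bigr],\label{det1}\\
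m(z)\,b^T(D_+-z)^{-1}b=(a-z)\bar m(z)-1.\label{det2}
\end{gather}
\end{lemma}

\begin{proof}
Let $P=\det(D-z)$ and $S=b^T\adj(D-z)\,b$. Then $\det(F-z)=(a-z)P-S$, and $\bar m=P/\det(F-z)$ by Cramer's rule. Hence
\[
\frac{S}{\det(F-z)}=(a-z)\bar m-1=\sum_jp_j\frac{a-y_j}{y_j-z}.
\]
For all $s$, we have $\det(D-z-s\,bb^T)=P-sS$. At $s=(1-\phi)/\alpha$, this gives \eqref{det1}. Its derivative at the same point gives $b^T\adj(D_+-z)\,b=S$, and \eqref{det2} follows.
\end{proof}

We use a family of potentials, indexed by a level $t>0$, together with their integral:
\[
\Phi_t(A,G)=\frac12\sum_j\ln\Bigl(1+\frac{y_j^2}{t^2}\Bigr),\qquad
\Psi(A,G)=\int_1^\infty\Phi_t(A,G)\,dt=\sum_j\int_0^{y_j}\arctan s\,ds.
\]
They are nonnegative, whatever the signs of the $y_j$. For $z=\im t$, put $R_t=-zm(z)$ and $\bar R_t=-z\bar m(z)$. These are averages of the numbers $z/(z-y_j)$, whose moduli are $t/(y_j^2+t^2)^{1/2}\le1$.

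\begin{lemma}\label{lm-one}
We have $\Phi_t(A,G)-\Phi_t(A,G_+)=-\ln|R_t|\ge0$. Moreover,
\[
\Phi_1(A,G)-\Phi_1(A,G_+)\ge c(1-\tau)\ln(1+\nu^2),\qquad \Psi(A,G)-\Psi(A,G_+)\ge c\nu^2.
\]
\end{lemma}

\begin{proof}
The identity follows from \eqref{block} and \eqref{det1}. By convexity, $|R_t|^2\le\sum\pi_jt^2/(y_j^2+t^2)$. Since $1+y_j\ge1/\xi$, the ratio $(1+y_j^2)/(1+y_j)^2$ lies between two positive constants. So the last expression in \eqref{chi} gives
\[
|R_1|^{-2}\ge1+\frac{\sum\pi_jy_j^2/(1+y_j^2)}{\sum\pi_j/(1+y_j^2)}
\ge1+\frac{c(1-\tau)\beta\nu^2}{C\beta}.
\]
The bound for $\Phi_1$ now follows from Bernoulli's inequality.

Next, $-\ln|R_t|\ge\frac12\sum\pi_jy_j^2/(y_j^2+t^2)$. Integrating over $t\ge1$, we find that $\Psi$ decreases by at least
\[
\frac12\sum_j\pi_jy_j\arctan y_j\ge c\sum_j\frac{\pi_jy_j^2}{1+y_j}
=c\Bigl[\phi\nu^2+\frac{1-\phi}{\alpha}\sum_jp_jy_j^2\Bigr].
\]
It remains to note that $\sum p_jy_j^2\ge c\alpha\nu^2$. For $\alpha\le2$, this holds because $\nu^2\le\xi\sum p_jy_j^2$. For $\alpha>2$, it holds because $\sum p_jy_j^2\ge a^2\ge\alpha^2/4$ and $\nu^2\le\alpha+\xi$.
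\end{proof}

So far, the direction $u$ has been arbitrary. In the classical methods, the direction that follows $u$ is
\begin{equation}\label{next}
u_+=G_+^{-1}(G-A)u=\begin{pmatrix}a\\ (I+D_+)^{-1}b\end{pmatrix}.
\end{equation}
Let $\rho=\|u_+\|_A/\|u\|_A$.

\begin{lemma}\label{lm-rho}
We have $\rho\le C\nu(1+\nu^2)$.
\end{lemma}

\begin{proof}
Let $S=I+D-bb^T/\alpha$. Since $I+D_+\succeq S$ and $I+D_+\succeq\xi^{-1}I$, we have $\rho^2\le a^2+\xi\,b^TS^{-1}b$. Block inversion of $G$ gives $\beta=1/\alpha+b^TS^{-1}b/\alpha^2$, so that $\nu^2=a^2/\alpha+b^TS^{-1}b/\alpha^2$. Hence $\rho^2\le(\alpha+\xi\alpha^2)\nu^2$, and we use \eqref{nu}.
\end{proof}

We come to the key inequality. For use with non-quadratic functions, we allow the target to move between the two updates.

\begin{lemma}\label{lm-two}
Let $u_+\ne0$, $e^{-\delta}A\preceq A'\preceq e^\delta A$ and $G_+\succeq\xi^{-1}A'$. Let $R_t'$ and $\nu'$ refer to the update $\Broyd_{\phi'}(A',G_+,u_+)$, where $\phi'\in[0,1]$. Then, for all $t\in(0,1]$,
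\[
-\log_2|R_tR_t'|\ge2-C\varepsilon,\qquad\text{where}\quad\varepsilon=\nu+\nu'+\frac t\nu+\frac\delta t.
\]
\end{lemma}

\begin{proof}
Put $z=\im t$ and omit the subscript $t$. Since $|RR'|\le1$, we may assume that $\varepsilon$ is below a small constant. It then suffices to show that $|RR'|\le\frac14+C\varepsilon$. Note that $t,\delta\le\varepsilon$.

\emph{Preliminary estimates.} Multiplying \eqref{det1} by $-z$ gives $|R-\bar R|\le(|a|+2t)/\alpha\le C\varepsilon$. Likewise, $|R'-\bar R'|\le C\varepsilon$. Let $\bar R_+,\nu_+,\alpha_+,y_j^+,p_j^+$ refer to the triple $(A,G_+,u_+)$. We have
\[
\bar R'=-z\,\frac{(A'u_+)^T\bigl(G_+-(1+z)A'\bigr)^{-1}A'u_+}{u_+^TA'u_+},
\]
and $\bar R_+$ is given by the same formula with $A=I$ in place of $A'$. The two inverses have norm at most $C/t$, so they differ by at most $C\delta/t^2$. Hence $|\bar R'-\bar R_+|\le C\delta/t$. The triangle inequality gives $\nu_+\le C(\nu'+\delta)$. Altogether,
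\begin{equation}\label{prelim}
|R-\bar R|+|R'-\bar R_+|+\nu_+\le C\varepsilon,\qquad\alpha,\alpha_+\le3.
\end{equation}
Since $D_+\preceq D$, every vector $x$ satisfies
\[
\|x\|_{G_+}^2\le\|x-(u^Tx)u\|_G^2+(u^Tx)^2\le2\|x\|_G^2+7|x|^2\le C\|x\|_G^2.
\]
Put $g=Fu=G_+u_+$. Then $\nu^2=g^TG^{-1}g\le Cg^TG_+^{-1}g=C\alpha_+\rho^2$. Therefore $t/\rho\le C\varepsilon$.

\emph{The angle between the directions.} Let $\sigma=u^Tu_+/\rho=a/\rho$ be its cosine. Put $h(y)=t/(y^2+t^2)^{1/2}\in(0,1]$ and $x=h(F)u$. Then
\[
|u-x|^2=\sum_jp_j(1-h(y_j))^2\le1-\sum_jp_jh(y_j)\le1-|\bar R|.
\]
Also, $|x^TFu|\le t$ and $\|x\|_G^2\le\alpha$. Since $u_+=Fu-F_+u_+$, we get
\[
|x^Tu_+|\le t+\|x\|_{G_+}\|F_+u_+\|_{G_+}^*\le t+C\nu_+\rho\le C\varepsilon\rho.
\]
Thus $|\sigma|\le|u-x|+C\varepsilon$, and
\begin{equation}\label{cos}
\sigma^2\le1-|\bar R|+C\varepsilon.
\end{equation}

\emph{The second update.} We evaluate $-z\,g^T(F_+-z)^{-1}g$ in two ways, first by \eqref{block} and then in an eigenbasis of $F_+$:
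\[
a^2-z\,b^T(D_+-z)^{-1}b=\rho^2\sum_jp_j^+(1+y_j^+)^2\frac{z}{z-y_j^+}=\rho^2(\bar R_++\zeta).
\]
Here $|\zeta|\le t\sum p_j^+(2+y_j^+)\le4t$, because $|y/(z-y)|\le1$ for real $y$. By \eqref{det2}, we have $R\,b^T(D_+-z)^{-1}b=(a-z)\bar R+z$. Multiplying the last display by $R/\rho^2$, we obtain
\[
|R\bar R_+|\le\sigma^2|R|+\frac{t(|a|+2t)}{\rho^2}+4t\le\sigma^2|R|+C\varepsilon.
\]
Together with \eqref{prelim} and \eqref{cos}, this gives $|RR'|\le|\bar R|(1-|\bar R|)+C\varepsilon\le\frac14+C\varepsilon$.
\end{proof}

\section{Unconstrained quadratic minimization}\label{sec-quad}

Let $f$ be a quadratic function with Hessian $A$. Suppose that $\mu B\preceq A\preceq LB$ for a given matrix $B\succ0$ and constants $L\ge\mu>0$, and put $\kappa=L/\mu$. We study the scheme of \cite{RN}:
\begin{equation}\label{sch-quad}
\boxed{\begin{array}{l}
\text{Choose $x_0$ and set $G_0=LB$. For $k\ge0$, choose $\phi_k\in[0,1]$ and set}\\[2pt]
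u_k=-G_k^{-1}\nabla f(x_k),\qquad x_{k+1}=x_k+u_k,\qquad G_{k+1}=\Broyd_{\phi_k}(A,G_k,u_k).
\end{array}}
\end{equation}
The residual is $\lambda_k=\|\nabla f(x_k)\|_A^*$. We write $\nu_k$ and $R_{t,k}$ for the quantities of Section~\ref{sec-broyd} at iteration $k$. If some $u_k$ vanishes, then the method has found the minimizer. In that case, we put $\nu_i=0$ for $i\ge k$ and let all other sums stop there.

Let $\bar\tau\in[0,1]$ be an upper bound for the parameters $\tau$ of all the updates, and define
\begin{equation}\label{Q}
Q=\min\Bigl\{\kappa,\ \frac{\ln(2\kappa)}{1-\bar\tau}\Bigr\}\ge\ln(2\kappa).
\end{equation}
For BFGS, $Q=\ln(2\kappa)$. The choice $\bar\tau=1$, $Q=\kappa$ is valid for every method in the class.

The following lemma turns the two-step inequality into a rate. It is proved in Section~\ref{sec-app}.

\begin{lemma}\label{lm-count}
Let $K_0\ge d$, $C_0\ge1$ and $\ell\in\{0,1\}$. Let $\nu_0,\nu_1,\ldots\ge0$ satisfy $\sum_i\ln(1+\nu_i^2)\le K_0$. Suppose that, for every $t\in(0,1]$ and every finite set $\mathcal I\subseteq\{i:\nu_i\ge t\}$,
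\begin{equation}\label{count}
\sum_{i\in\mathcal I}\Bigl[1-C_0\Bigl(\nu_i+\nu_{i+1}+\frac t{\nu_i}\Bigr)\Bigr]
\le d\log_2\frac1t+K_0+\ell C_0\ln\Bigl(2+\log_2\frac1t\Bigr).
\end{equation}
Then there is a constant $C$, depending only on $C_0$, such that
\[
\prod_{i<k}C_0\nu_i(1+\nu_i^2)\le2^{-K_0}\,2^{-\frac{(k-K)^2}{2d}}\qquad\text{whenever}\quad k\ge K:=C(K_0+\ell\ln k).
\]
\end{lemma}

\begin{theorem}\label{th-quad}
There is an absolute constant $C$ such that, in scheme \eqref{sch-quad},
\[
\lambda_k\le2^{-\frac{(k-K)^2}{2(n-1)}}\lambda_0\qquad\text{for all}\quad k\ge K:=CnQ.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lm-eig}, $A\preceq G_k\preceq\kappa A$ for all $k$. Since $\nabla f(x_{k+1})=-(G_k-A)u_k$, consecutive steps are related by \eqref{next}. We have $\Phi_1(A,G_0)\le n\ln\kappa$ and $\Psi(A,G_0)\le2n\kappa$. So Lemma~\ref{lm-one} gives $\sum_i\ln(1+\nu_i^2)\le CnQ$.

By \eqref{block}, the matrix $G_1-A$ is singular. Hence, for $t\le1$,
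\[
\sum_{i\ge1}-\log_2|R_{t,i}|\le\frac{\Phi_t(A,G_1)}{\ln2}\le d\log_2\frac\kappa t.
\]
Sum the inequality of Lemma~\ref{lm-two}, with $\delta=0$, over the pairs $(i,i+1)$ with $i\in\mathcal I\setminus\{0\}$. Each update belongs to at most two pairs, so we obtain \eqref{count} with $K_0=CnQ$ and $\ell=0$. Finally, Lemma~\ref{lm-rho} gives
\[
\lambda_k\le\kappa\|u_k\|_A\le\kappa\|u_0\|_A\prod_{i<k}C\nu_i(1+\nu_i^2),\qquad\|u_0\|_A\le\lambda_0.
\]
We may assume that $2^{K_0}\ge\kappa$, and the claim follows from Lemma~\ref{lm-count}.
\end{proof}

\section{Minimization of general functions}\label{sec-gen}

We keep the assumptions of \cite{RN}. The function $f$ is twice differentiable, and
\begin{equation}\label{ass}
\mu B\preceq\nabla^2f(x)\preceq LB,\qquad\nabla^2f(y)-\nabla^2f(x)\preceq M\|y-x\|_z\nabla^2f(w)
\end{equation}
for all $x,y,z,w$, where $M\ge0$. The second condition is strong self-concordance. It holds for every strongly convex function with a Lipschitz Hessian \cite[Example~4.1]{RNgreedy}. The scheme is
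\begin{equation}\label{sch}
\boxed{\begin{array}{l}
\text{Choose $x_0$ and set $G_0=LB$. For $k\ge0$, choose $\phi_k\in[0,1]$ and set}\\[2pt]
u_k=-G_k^{-1}\nabla f(x_k),\qquad x_{k+1}=x_k+u_k,\qquad G_{k+1}=\Broyd_{\phi_k}(J_k,G_k,u_k),
\end{array}}
\end{equation}
where $J_k=\int_0^1\nabla^2f(x_k+su_k)\,ds$. The update needs only $J_ku_k=\nabla f(x_{k+1})-\nabla f(x_k)$. Let $\lambda_k=\|\nabla f(x_k)\|_{x_k}^*$ and $r_k=\|u_k\|_{x_k}$. The symbols $\nu_k$ and $R_{t,k}$ now refer to $(J_k,G_k,u_k)$, and $Q$ is defined by \eqref{Q}. Consecutive steps are again related by \eqref{next}, with $A=J_k$.

\begin{lemma}[{\cite[Lemmas 4.1 and 4.2, Theorem 4.1]{RN}}]\label{lm-RN}
In scheme \eqref{sch}, the following hold.
\begin{itemize}
\item[(a)] $(1+\frac{Mr_k}2)^{-1}\nabla^2f(x)\preceq J_k\preceq(1+\frac{Mr_k}2)\nabla^2f(x)$ for $x\in\{x_k,x_{k+1}\}$.
\item[(b)] $\lambda_{k+1}\le(1+\frac{Mr_k}2)\theta_k\lambda_k$, where $\theta_k=\|(G_k-J_k)u_k\|_{J_k}^*/\|G_ku_k\|_{J_k}^*$.
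\item[(c)] If $M\lambda_0\le\frac{\ln(3/2)}{4\kappa}$, then $M\sum_{k\ge0}r_k\le\frac12\ln\frac32$.
\end{itemize}
\end{lemma}

Put $\delta_k=M(r_k+r_{k+1})/2$. By (a), $e^{-\delta_k}J_k\preceq J_{k+1}\preceq e^{\delta_k}J_k$. So, for any $G\succ0$, replacing $J_k$ by $J_{k+1}$ changes each of the ordered numbers $\ln(1+y_j)$ by at most $\delta_k$. Since $|y|(1+y)/(y^2+t^2)\le2/t$ for $t\in(0,1]$, it follows that
\begin{equation}\label{move}
\Phi_t(J_{k+1},G)\le\Phi_t(J_k,G)+2n\delta_k/t,\qquad t\in(0,1].
\end{equation}
We first establish a crude rate, and then use it to control these perturbations.

\begin{lemma}\label{lm-crude}
Suppose that $M\sum_{i\le k}r_i\le\ln2$. Then, for all $i\le k$, both $G_i$ and $G_{i+1}$ lie between $\frac12J_i$ and $2\kappa J_i$, and $r_{i+1}\le C\nu_i(1+\nu_i^2)r_i$. Moreover, $\sum_{i\le k}\ln(1+\nu_i^2)\le CnQ$, and
\begin{equation}\label{crude}
cr_i\le\lambda_i\le C\kappa r_i,\qquad r_j\le2^{CnQ-(j-i)}r_i\qquad(0\le i\le j\le k+1).
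\end{equation}
\end{lemma}

\begin{proof}
We have $J_0\preceq G_0\preceq\kappa J_0$ and $\sum_{i<k}\delta_i\le\ln2$. So the matrix inequalities follow by induction from Lemma~\ref{lm-eig}, and Section~\ref{sec-broyd} applies with $\xi=2$. The bounds on $\lambda_i$ and $r_{i+1}$ now follow from Lemmas \ref{lm-RN}(a) and~\ref{lm-rho}.

Initially, $\Phi_1\le n\ln\kappa$ and $\Psi\le2n\kappa$. The passage from $J_i$ to $J_{i+1}$ increases $\Phi_1$ by at most $2n\delta_i$. It increases $\Psi$ by at most $4n\kappa\delta_i$, because $(1+y)|\arctan y|\le4\kappa$ for the eigenvalues involved. Thus Lemma~\ref{lm-one} gives the bound on the sum.

Finally, considering small and large $\nu_i$ separately, we see that $r_{i+1}\le\frac12(1+\nu_i^2)^Cr_i$. Multiplying these inequalities gives the last claim.
\end{proof}

\begin{lemma}\label{lm-region}
There is an absolute constant $c>0$ such that the condition
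\begin{equation}\label{region}
M\lambda_0\le\max\Bigl\{\frac{\ln(3/2)}{4\kappa},\ \frac c{nQ}\Bigr\}
\end{equation}
implies $M\sum_{k\ge0}r_k\le\ln2$.
\end{lemma}

\begin{proof}
For the first term of the maximum, this is Lemma~\ref{lm-RN}(c). For the second, we use induction, starting from $r_0\le\lambda_0$. Suppose that $M\sum_{i\le k}r_i\le\ln2$. For $i\le k$, we have $G_i\succeq\frac12J_i$, and so $\theta_i\le1$. By Lemma~\ref{lm-RN}(b), $\lambda_i\le2\lambda_0$ for $i\le k+1$. Then \eqref{crude} gives $r_i\le C\lambda_0\min\{1,2^{CnQ-i}\}$. Hence $M\sum_{i\le k+1}r_i\le CnQM\lambda_0\le\ln2$, provided that $c$ is small enough.
\end{proof}

The first term in \eqref{region} is the hypothesis of \cite[Theorem~4.2]{RN}. An enlargement like the second term appears in \cite{RNnew}. We can now prove our main result.

\begin{theorem}\label{th-main}
There is an absolute constant $C$ with the following property. If $f$ satisfies \eqref{ass} and $x_0$ satisfies \eqref{region}, then, in scheme \eqref{sch},
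\[
\lambda_k\le2^{-\frac{(k-K)^2}{2(n-1)}}\lambda_0\qquad\text{whenever}\quad k\ge K:=C(nQ+\ln k).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lm-region}, the conclusions of Lemma~\ref{lm-crude} hold for all indices. In particular,
\[
\lambda_k\le C\kappa\lambda_0\prod_{i<k}C\nu_i(1+\nu_i^2).
\]
In view of Lemma~\ref{lm-count}, it suffices to prove \eqref{count} with $\ell=1$ and $K_0=CnQ$, where we may again assume that $2^{K_0}$ exceeds the factor $C\kappa$. Fix $t\in(0,1]$. The error in \eqref{move} is too large while $\delta_i\gg t$, so we let the level descend to $t$ gradually.

For $i\ge1$, let $\epsilon_i=M\sup_{j\ge i-1}r_j$. This sequence is nonincreasing, and $\delta_{i-1},\delta_i\le\epsilon_i$. By \eqref{crude}, $\epsilon_i\le2^{CnQ-i}$. Call $i$ \emph{exceptional} if $\nu_i\le\epsilon_i^{1/4}$. For such $i$, Lemma~\ref{lm-crude} gives
\[
\epsilon_{i+2}\le2^{CnQ}Mr_{i+1}\le2^{CnQ}\epsilon_i^{5/4}.
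\]
Hence there is an index $1\le i_0\le CnQ$ such that, for all $i\ge i_0$,
\[
\epsilon_i\le2^{i_0-i-1},\qquad\text{and}\qquad\epsilon_{i+2}\le\epsilon_i^{9/8}\ \text{ if $i$ is exceptional}.
\]
An exceptional index $i\ge i_0$ with $\nu_i\ge t$ satisfies $t^4\le\epsilon_i\le\frac12$. So there are at most $C\ln(2+\log_2\frac1t)$ such indices. Each term on the left of \eqref{count} is at most $1$. We may therefore assume that $\mathcal I$ contains only non-exceptional indices $i\ge i_0$.

Define
\[
t_i=\max\{t,\epsilon_i^{1/2}\},\qquad V_i(s)=\Phi_s(J_{i-1},G_i)+d\ln s.
\]
By \eqref{block}, one eigenvalue $y_j$ of the pair $(J_{i-1},G_i)$ is zero. So $V_i(s)=\frac12\sum\ln(s^2+y_j^2)$, where the sum is over the other $d$ eigenvalues. Thus $V_i$ is increasing, and $d\ln t\le V_i(t_i)\le d\ln(3\kappa)$. Lemma~\ref{lm-one} and \eqref{move}, each applied twice, give
\[
V_{i+2}(t_{i+2})\le V_{i+2}(t_i)\le V_i(t_i)+\ln|R_{t_i,i}R_{t_i,i+1}|+4n\epsilon_i^{1/2}.
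\]
Summing over $i\ge i_0$, we obtain
\[
\sum_{i\ge i_0}-\log_2|R_{t_i,i}R_{t_i,i+1}|\le2d\log_2\frac{3\kappa}t+Cn.
\]
All terms on the left are nonnegative. For $i\in\mathcal I$, we have $t_i/\nu_i\le t/\nu_i+\epsilon_i^{1/4}$ and $\delta_i/t_i\le\epsilon_i^{1/2}$. By Lemma~\ref{lm-two}, the $i$th term is then at least
\[
2-C\bigl(\nu_i+\nu_{i+1}+t/\nu_i+\epsilon_i^{1/4}\bigr).
\]
Since $\sum_{i\ge i_0}\epsilon_i^{1/4}\le C$, this proves \eqref{count}.
\end{proof}

The asymptotic rate does not depend on the initialization.

\begin{corollary}\label{cor}
Let $f$ satisfy \eqref{ass}. Modify \eqref{sch} by allowing any $x_0$, any $G_0\succ0$, and steps $u_k=-h_kG_k^{-1}\nabla f(x_k)$ with $h_k>0$. If $\sum_k|u_k|<\infty$ and $h_k=1$ for all large $k$, then
\[
\limsup_{k\to\infty}\frac{\log_2\lambda_k}{k^2}\le-\frac1{2(n-1)}.
\]
\end{corollary}

\begin{proof}
Discard finitely many iterations, so that $h_k\equiv1$ and $M\sum r_k\le\ln2$. Choose $\xi_0\ge1$, and increase $\kappa$ if necessary, so that $\xi_0^{-1}J_0\preceq G_0\preceq\kappa J_0$. The proofs of Lemma~\ref{lm-crude} and Theorem~\ref{th-main} use the initialization only through these bounds. They apply with $\xi=2\xi_0$, and with constants that depend on $\xi_0$.
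\end{proof}

Both hypotheses hold for a fixed $\phi\in[0,1)$ and a Wolfe line search that tries the unit step first and has a sufficient-decrease parameter below $\frac12$; see \cite{BNY}.

\section{Lower bounds}\label{sec-low}

We now show that Theorems \ref{th-quad} and~\ref{th-main} are sharp, already on quadratic functions. In this section, $\phi_k\equiv\phi\in[0,1]$ and $\kappa\ge2$. We take $Q=\ln(2\kappa)$ if $\phi=0$, and $Q=\kappa$ otherwise.

\begin{theorem}\label{th-low}
There are absolute constants $c,C>0$ with the following property. For every $k\ge Cn(Q+\ln n)$, there are $A$, $B$ and $x_0$, with $\mu B\preceq A\preceq LB$ and $L/\mu=\kappa$, for which scheme \eqref{sch-quad} gives
\[
\lambda_k\ge2^{-\frac{(k-K_-)^2}{2(n-1)}}\lambda_0>0,\qquad
K_-=\begin{cases}(n-1)(cQ-C)&\text{if }\phi\in\{0,1\},\\ -C(n-1)&\text{if }0<\phi<1.\end{cases}
\]
\end{theorem}

We take $A=I$, $\mu=1$ and $L=\kappa$. By choosing $B$ and $x_0$, we can prescribe any $G_0$ with $I\preceq G_0\preceq\kappa I$ and any $u_0\ne0$. It is convenient to describe the method by the eigenvalues of $F=G-I$ and the \emph{weights} $w_l=p_l/p_0$.

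\begin{lemma}\label{lm-spec}
Suppose that $F$ has eigenvalues $0=y_0<y_1<\dots<y_d$ and that all $p_l$ are positive. Then the same is true of $(F_+,u_+)$. For $l\ge1$, the eigenvalue $y_l^+$ is the zero of $m$ in $(y_{l-1},y_l)$, and
\begin{equation}\label{map}
w_l^+=\frac1{a^2(1+y_l^+)^2\,\chi(y_l^+)\,m'(y_l^+)}.
\end{equation}
\end{lemma}

\begin{proof}
On each of these intervals, $m$ increases from $-\infty$ to $+\infty$. By \eqref{det1}, its zeros are the eigenvalues of $D_+$. By \eqref{chi} and \eqref{det1}, $m=\chi\bar m+(1-\phi)/\alpha$. So $(a-z)\bar m(z)-1=-1/\chi(z)$ at each zero $z$ of $m$. Letting $z\to y_l^+$ in \eqref{det2}, we find that the squared coordinate of $b$ along the corresponding eigenvector is $1/(\chi(y_l^+)m'(y_l^+))$. It remains to use \eqref{next}.
\end{proof}

For $d=1$, we obtain the \emph{planar map}
\begin{equation}\label{plane}
y^+=\frac y{1+w}\cdot\frac{1+\phi a}{1+a},\qquad w^+=\frac1{w(1+y^+)^2},\qquad\text{where}\quad a=\frac{yw}{1+w}.
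\end{equation}
For BFGS and DFP, this is the two-dimensional iteration studied by Powell \cite{Powell}. We need an orbit that has his slow initial phase and then attains the factor $\frac14$ of Lemma~\ref{lm-two}. Put
\[
\dist\bigl((y,w),(y',w')\bigr)=|\ln(y/y')|+100\,|\ln(w/w')|.
\]
The next lemma is proved in Section~\ref{sec-app}.

\begin{lemma}\label{lm-plane}
The map \eqref{plane} has an orbit $(\hat y_i,\hat w_i)_{i\ge0}$ with the following properties, where $N$ is an integer.
\begin{itemize}
\item[(a)] The $\hat y_i$ decrease, $\hat y_0\le(\kappa-1)/2$, and $(1+\hat y_{i+1})^{-2}\le\hat w_i\le1$.
\item[(b)] $\hat y_i\le2^{CQ-i}$ and $1+1/\hat y_i\le17\cdot2^{\max\{i-N,0\}}$.
\item[(c)] $0\le N\le CQ$. If $\phi\in\{0,1\}$, then $N\ge cQ-C$.
\item[(d)] If a state is at distance $\Delta\le1$ from $(\hat y_i,\hat w_i)$, then its image is at distance at most $(1.01+C\min\{1,\hat y_i\})\Delta$ from $(\hat y_{i+1},\hat w_{i+1})$.
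\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th-low}]
Let $T=\lceil k/d\rceil$. We construct a run of $d$ phases, each of length $T$. In phase $j$, the \emph{active} eigenvalue $y_j$ follows the planar orbit. We call $y_1,\dots,y_{j-1}$ \emph{spent}, and $y_{j+1},\dots,y_d$ \emph{dormant}. Each dormant weight must become significant at exactly the right iteration, and we arrange this by a fixed-point argument.

Write $X\lesssim Y$ if $X\le(2^QnT)^CY$ for an absolute constant $C$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Only finitely many such constants occur. If the constant in the lower bound on $k$ is large enough, every hidden factor is at most $2^{T/100}$. Note that $\kappa\asymp1$, $\hat y_i\asymp2^{-i}$ and $\hat w_i\asymp1$. Put
\[
\eta=2^{-T/5},\qquad\omega=2^{-3T/2},\qquad y_*=\hat y_T,\qquad\bar y_l=\hat y_0+(l-1)\eta\le\kappa-1\quad(1\le l\le d).
\]

\emph{1. An auxiliary process.} Take any array of numbers
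\begin{equation}\label{box}
\omega_{l,s}\in[8^{-nT^2},\omega],\qquad2\le l\le d,\quad0\le s<(l-1)T.
\end{equation}
Start from $y_0=0$, $w_0=1$ and $y_l=\bar y_l$. At iteration $s=(j-1)T+i$, where $0\le i<T$, first overwrite $w_l:=\omega_{l,s}$ for $l>j$. If $i=0$, also overwrite $w_j:=\hat w_0(w_0+\dots+w_{j-1})$. Then apply the map of Lemma~\ref{lm-spec}. For $l>j$, record the growth factor $\gamma_{l,s}=w_l^+/w_l$.

Put $\tilde w=w_j$ if $i\ge1$, and $\tilde w=\hat w_0$ if $i=0$. We prove the following claims by induction on $s$. They include the case $i=T$, which refers to the output of the last iteration of the phase.
\begin{itemize}
\item[(i)] $0\le\bar y_l-y_l\le s2^{-T}$ for $l>j$, and also for $l=j$ if $i=0$.
\item[(ii)] $\dist\bigl((y_j,\tilde w),(\hat y_i,\hat w_i)\bigr)\le2^{-T/10}$.
\item[(iii)] If $i\ge1$, then $y_{j-1}\le(\frac12+j2^{-T/20})y_*\le0.6\,y_*$ and $W:=w_1+\dots+w_{j-1}\le\omega$.
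\end{itemize}
For $i=0$, the claims for the previous phase give $y_{j-1}\le2y_*$ and $W\le2$. So, at every iteration,
\[
\pi_l\asymp w_l,\qquad\pi_0\asymp\pi_j\asymp1,\qquad a\asymp y_j\asymp2^{-i},\qquad1+z\asymp\chi(z)\asymp1\quad(0\le z\le y_d).
\]

\emph{2. The active eigenvalue.} Mark with a tilde the quantities of the planar state $(y_j,\tilde w)$. This state is obtained from ours by deleting the dormant weights, and by either deleting the spent weights (if $i\ge1$) or moving the spent eigenvalues to zero (if $i=0$). We have $\omega/y_j\lesssim2^{-T/2}$, and $y_{j-1}/y_j\lesssim2^{-T}$ when $i=0$. So $a$ and $\chi$ agree with $\tilde a$ and $\tilde\chi$ up to a relative error $\lesssim2^{-T/2}$.

The zero $\tilde z$ of $\tilde m$ satisfies $\tilde z\asymp y_j-\tilde z\asymp y_j$. By (ii) and Lemma~\ref{lm-plane}(d), $\tilde z\ge0.9\,\hat y_{i+1}\ge0.9\,y_*$. In view of (iii), its distance from every pole of $m$ is $\gtrsim y_j$. Hence, for $|z-\tilde z|\le2^{-T/4}y_j$,
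\[
y_j|m-\tilde m|+y_j^2|m'-\tilde m'|\lesssim2^{-T/2},\qquad y_j^2\tilde m'\asymp1,\qquad y_j^3|\tilde m''|\lesssim1.
\]
It follows that $|y_j^+/\tilde z-1|\lesssim2^{-T/2}$. By \eqref{map}, the state $(y_j^+,w_j^+)$ is at distance $\lesssim2^{-T/2}$ from the planar image of $(y_j,\tilde w)$.

At the start of the phase, the distance in (ii) is $\lesssim\eta$, by (i). By Lemma~\ref{lm-plane}(b), $\sum_i\min\{1,\hat y_i\}\le CQ$. So, by Lemma~\ref{lm-plane}(d), the distance remains $\lesssim1.01^T\eta$ throughout the phase. This proves (ii).

\emph{3. The dormant eigenvalues.} Let $l>j$, and put $m_l(z)=m(z)-\pi_l/(y_l-z)$. By (i), the interval $[y_l-\eta/3,y_l]$ is at distance at least $\eta/3$ from the poles of $m_l$. On this interval, the poles $y_0,\dots,y_j$ contribute negative terms, and the other dormant poles contribute $\lesssim\omega/\eta$ in modulus. Hence
\[
1\lesssim-m_l\lesssim\eta^{-1},\qquad0<m_l'\lesssim\eta^{-2}.
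\]
In particular, $m<0$ at the left endpoint, so $y_l^+$ lies in this interval. Then $y_l-y_l^+=\pi_l/|m_l(y_l^+)|\lesssim\omega$, which proves (i). Moreover, $\pi_lm'=m_l^2+\pi_lm_l'$ at $y_l^+$. So \eqref{map} gives
\begin{equation}\label{gamma}
\eta^24^i\lesssim\gamma_{l,s}\lesssim4^i.
\end{equation}

\emph{4. The spent eigenvalues.} Let $j\ge2$, and suppose first that $i=0$. The points $y_0,\dots,y_{j-1}$ and $y_1^+,\dots,y_{j-1}^+$ lie in $[0,2y_*]$. So $m'(y_l^+)\ge\pi_0/(2y_*)^2$ for $1\le l<j$, and \eqref{map} gives $W^+\lesssim4^{-T}$.

To bound $y_{j-1}^+$, put $\vartheta=\frac12+j2^{-T/20}$. By the claims for the previous phase and Lemma~\ref{lm-plane}(a), both $y_{j-1}/y_*$ and $\pi_{j-1}/\pi_0$ are $1+O(2^{-T/10})$. The poles $y_1,\dots,y_{j-2}$ are at most $(\vartheta-2^{-T/20})y_*$, and their total weight is at most $\omega$. The poles $y_j,\dots,y_d$ contribute positive terms to $m(\vartheta y_*)$. Therefore
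\[
\frac{y_*}{\pi_0}\,m(\vartheta y_*)\ge\frac1{1-\vartheta}-\frac1\vartheta-C2^{-T/10}\ge8\cdot2^{-T/20}-C2^{-T/10}>0.
\]
Thus $y_{j-1}^+<\vartheta y_*$. Since the eigenvalues never increase, this proves the first part of (iii) for the whole phase.

Now let $i\ge1$, and let $z=y_l^+\le0.6\,y_*$ with $1\le l<j$. The poles $y_0$ and $y_j$ contribute to $m(z)$ the amount
\[
(\pi_0+\pi_j)\,\frac{z-z^\circ}{z(y_j-z)},\qquad\text{where}\quad z^\circ=\frac{\pi_0y_j}{\pi_0+\pi_j}.
\]
As in Step~2, $z^\circ\ge0.8\,y_*$ and $z^\circ\asymp y_j$. So this amount has modulus $\gtrsim2^T$. The dormant poles contribute $\lesssim\omega$. Since $m(z)=0$, the spent poles must contribute $\gtrsim2^T$ in modulus. By the Cauchy--Schwarz inequality, $m'(z)\gtrsim4^T/W$. Hence \eqref{map} gives $W^+\le2^{T/100}4^{i-T}W$. The product of these factors over $1\le i\le i'$, for any $i'<T$, is at most $(2^{T/100-T})^{i'}\le1$. So $W\lesssim4^{-T}$ throughout the phase, which completes the proof of (iii).

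\emph{5. The fixed point.} Let $w_l^\circ\asymp1$ be the value assigned to $w_l$ at the start of phase $l$. Define a new array by
\[
\omega_{l,s}'=w_l^\circ\Big/\prod_{r=s}^{(l-1)T-1}\gamma_{l,r}.
\]
By \eqref{gamma}, the last factor of the product is $\gtrsim2^{8T/5}$. The other factors split into blocks, each lying within one phase and ending at $i=T-2$ or $i=T-1$. Over such a block, the geometric mean of $4^i$ is at least $2^{T-2}$, so the product over the block is at least $1$. Hence $\omega_{l,s}'\lesssim2^{-8T/5}$, and so $\omega_{l,s}'\le\omega$. Also $\omega_{l,s}'\ge8^{-nT^2}$, because each factor is at most $8^T$.

Thus we have a map from the box \eqref{box} to itself. It is continuous, since all weights are positive and all eigenvalues are simple. By Brouwer's theorem, it has a fixed point. (For $d=1$, the array is empty.) At a fixed point, the overwriting changes nothing after the first iteration. So the auxiliary process is a true run of \eqref{sch-quad}.

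\emph{6. The residual.} By \eqref{next}, (ii) and (iii), this run satisfies
\[
|u_{s+1}|/|u_s|\ge a\ge p_jy_j\ge\hat y_i\hat w_i/4.
\]
The identity $\hat w_i\hat w_{i+1}=(1+\hat y_{i+1})^{-2}$ and Lemma~\ref{lm-plane}(a) give
\[
\prod_{i<T}\hat w_i=\Bigl(\frac{\hat w_0}{\hat w_T}\Bigr)^{1/2}\prod_{i<T}\frac1{1+\hat y_{i+1}}\ge\frac1\kappa\prod_{i<T}\frac1{1+\hat y_i}.
\]
By Lemma~\ref{lm-plane}(b), each phase therefore multiplies $|u|$ by at least
\[
\kappa^{-1}68^{-T}2^{-(T-N)^2/2}\ge\kappa\,2^{-(T-N+C)^2/2},
\]
where we used $T\ge2N$ and $T\ge\log_2\kappa$. The residuals are nonincreasing, because $\nabla f(x_{s+1})=(I-G_s^{-1})\nabla f(x_s)$ and $G_s\succeq I$. Since $\lambda_{dT}\ge|u_{dT}|$ and $\lambda_0\le\kappa|u_0|$, we conclude that
\[
\lambda_k\ge\lambda_{dT}\ge2^{-d(T-N+C)^2/2}\lambda_0.
\]
It remains to use $T\le k/d+1$ and Lemma~\ref{lm-plane}(c).
\end{proof}

\section{Discussion}\label{sec-disc}

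Let us restate the results in terms of complexity. By Theorem~\ref{th-main}, the inequality $\lambda_k\le\epsilon\lambda_0$, for $\epsilon\le e^{-e}$, is reached after
\[
\sqrt{2(n-1)\log_2(1/\epsilon)}+O\bigl(nQ+\ln\ln(1/\epsilon)\bigr)
\]
iterations. As $\epsilon\to0$, a bound of the form \eqref{old} gives only $O(\ln(1/\epsilon)/\ln\ln(1/\epsilon))$. On quadratic functions, the term $\ln\ln(1/\epsilon)$ disappears. In that case, for $\kappa$ above an absolute constant and all sufficiently small $\epsilon$, Theorems \ref{th-quad} and~\ref{th-low} show that the worst-case number of iterations is
\[
\sqrt{2(n-1)\log_2(1/\epsilon)}+\begin{cases}\Theta(n\ln\kappa)&\text{for BFGS},\\ \Theta(n\kappa)&\text{for DFP}.\end{cases}
\]
So the two methods have the same leading term, and the advantage of BFGS lies in the delay. For DFP, our delay also removes a factor $\ln\kappa$ from the estimate in \cite{RNnew}.

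The planar orbit of Lemma~\ref{lm-plane}, embedded in $\R^n$, is a single problem on which $\lambda_k\ge2^{-k^2/2-O(k)}$ for all $k$. Hence the R-order of convergence of these methods can be exactly one.

Next, we compare the classical methods with the greedy ones. In \cite[Section~5]{RN}, the bound $e^{-k(k-1)/(2n\kappa)}(n\kappa)^k$ for greedy BFGS is shown to overtake the bound \eqref{old} for classical BFGS. Our result reverses this comparison of bounds. The coefficient of $k^2$ is $\frac{\ln2}{2(n-1)}$ for the classical method and $\frac1{2n\kappa}$ for the greedy one, and the former is larger whenever $\kappa\ge\frac32$. The refined greedy and random methods of \cite{LYZ} have the rate $(1-1/n)^{k(k-1)/2}$, whose exponent is of the same order as ours. Unlike those methods, the classical ones need no Hessian-vector products.

Several points remain open. We have not optimized the absolute constants, so the estimates of \cite{RNnew} may be numerically better for $k$ close to $K$. We do not determine the constant in the delay, or whether the term $\ln k$ in Theorem~\ref{th-main} is necessary. Theorem~\ref{th-low} requires $k\ge Cn(Q+\ln n)$, and for $n\ge3$ its example depends on $k$. We do not know whether a single problem attains the coefficient $\frac1{2(n-1)}$ for all large $k$ when $n\ge3$.

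\section{Appendix}\label{sec-app}

\begin{proof}[Proof of Lemma~\ref{lm-count}]
In this proof, the constants depend on $C_0$. Put $\bar\nu_i=\min\{\nu_i,1\}$. Call $i$ \emph{regular} if $\nu_i,\nu_{i+1}\le1/(8C_0)$. By the first hypothesis, at most $CK_0$ indices are not regular.

For $s\in(0,1]$, apply \eqref{count} with $t=s/(4C_0)$ to the regular indices with $\nu_i>s$. Each term is at least $\frac12$. Hence the number of all indices with $\nu_i>s$ is at most $CK_0(1+\ln\frac1s)$. Integrating over $s$ gives $\sum_i\bar\nu_i\le CK_0$.

We may assume that $\nu_i>0$ for all $i<k$. Fix $T\ge0$, and put $K_1=K_0+\ell\ln(2+T)$. Apply \eqref{count} to the regular indices once more, and use the bound on $\sum\bar\nu_i$. For $0\le s\le T$, we get
\[
\sum_{i<k:\ \nu_i\ge2^{-s}}\Bigl(1-\frac{C_02^{-s}}{\bar\nu_i}\Bigr)\le ds+CK_1.
\]
Integrate this over $s\in[0,T]$. The index $i$ contributes at least $T+\log_2\bar\nu_i-C_0/\ln2$. This is also true when $\bar\nu_i<2^{-T}$, since the contribution is then zero. Using $\nu_i(1+\nu_i^2)\le\bar\nu_i(1+\nu_i^2)^2$, we obtain
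\[
K_0+\sum_{i<k}\log_2\bigl(C_0\nu_i(1+\nu_i^2)\bigr)\le-k(T-C_1)+\frac{dT^2}2+CK_1(T+1)
\]
for some constant $C_1$. Take $T=C_1+x$ with $1\le x\le k$. Since $d\le K_0$, the right-hand side is at most $-(k-K_2)x+dx^2/2$, where $K_2=C(K_0+\ell\ln k)$. If $k\ge K_2+d$, we can choose $x=(k-K_2)/d$, and the bound becomes $-(k-K_2)^2/(2d)$. This proves the claim for any $K$ with $K_2+d\le K\le k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm-plane}]
Along any orbit $(y_i,w_i)$ of \eqref{plane},
\[
\frac{y_i}{1+w_i+y_iw_i}\le y_{i+1}\le\frac{y_i}{1+w_i},\qquad w_iw_{i+1}=\frac1{(1+y_{i+1})^2}.
\]
The first inequality is an equality for BFGS, and the second for DFP. Since $(1+w)(1+w')\ge(1+\sqrt{ww'})^2$, we get
\begin{equation}\label{twostep}
\frac{y_{i+2}}{y_i}\le\Bigl(\frac{1+y_{i+1}}{2+y_{i+1}}\Bigr)^2,\qquad
\frac{w_{i+2}}{w_i}=\Bigl(\frac{1+y_{i+1}}{1+y_{i+2}}\Bigr)^2>1.
\end{equation}
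Thus $y_i\to0$ geometrically, and uniformly over $y_0\le\kappa$. The numbers $w_{2i}$ increase to a finite limit $w_\infty$, which depends continuously on the initial state. The numbers $w_{2i+1}$ increase to $1/w_\infty$.

Let $\Lambda=(\kappa-1)/2\ge\frac12$. The state $(\Lambda,1/\Lambda)$ and its image both lie in the rectangle
\[
\Lambda/4\le y\le\Lambda,\qquad1/9\le\Lambda w\le16,
\]
and their values of $w_\infty$ are reciprocal. By continuity, some state in this rectangle has $w_\infty=1$. We take its orbit, and omit the hats. Then all $w_i\le1$, and (a) follows.

Let $N$ be the last index with $y_N\ge\frac1{16}$. Since $w_i\le1$, we have $1+1/y_{i+1}\le2(1+1/y_i)$. This gives the second part of (b).

Let $N_1$ be the number of indices with $y_i\ge1$. For $i\ge N_1$, \eqref{twostep} gives $y_{i+2}/y_i\le\min\{\frac49,\frac14(1+y_{i+1})^2\}$. The first bound makes $\sum_{i\ge N_1}y_i\le C$, and the second then gives $y_i\le C\kappa2^{N_1-i}$ for all $i$. So the first part of (b), and the bound $N\le CQ$, will follow from $N_1\le CQ$. If $y_i\ge1$, then $y_{i+2}\le y_i-\frac13$ by \eqref{twostep}. Hence $N_1\le C\kappa$, which suffices when $\phi>0$.

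For BFGS, put $q_i=y_iw_i$. Then
\[
\frac{y_i}{y_{i+1}}=1+w_i+q_i,\qquad q_{i+1}=\frac{1+w_i+q_i}{q_i}\Bigl(\frac{y_{i+1}}{1+y_{i+1}}\Bigr)^2.
\]
So $\frac14\le q_{i+1}\le1+2/q_i$ whenever $y_{i+1}\ge1$. Since $q_0\in[\frac1{36},16]$, induction gives $q_i\in[\frac1{36},73]$ and $y_i/y_{i+1}\in[\frac{37}{36},75]$ for all $i<N_1$. Therefore $N_1\le C\ln(2\kappa)$ and $N\ge N_1-1\ge c\ln(2\kappa)-C$.

For DFP, we have $y_i-y_{i+1}=y_{i+1}w_i$. Since $y_1\ge y_0/2\ge\Lambda/8$, both $w_0$ and $w_1$ are at most $C/\Lambda$. As long as $y_i\ge y_0/2$, the second relation in \eqref{twostep} gives $w_i\le4\max\{w_0,w_1\}$, and so $y_i-y_{i+1}\le C$. Since $y_0/2\ge\frac1{16}$, this yields $N\ge c\kappa-C$. Thus (b) and (c) are proved.

For (d), differentiate \eqref{plane} in the coordinates $(\ln y,\ln w)$. The Jacobian is
\[
\begin{pmatrix}1&-w/(1+w)\\0&-1\end{pmatrix}+E,
\]
where the entries of $E$ are at most $C\min\{1,y\}$ in modulus. In the norm that defines $\dist$, the first matrix has norm at most $1.01$. On the segment joining the two states, $y\le e\hat y_i$. The claim follows from the mean value inequality.
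\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BDM} C.~G. Broyden, J.~E. Dennis, J.~J. Mor\'e. On the local and superlinear convergence of quasi-Newton methods. \emph{J. Inst. Math. Appl.} 12 (1973), 223--245.

\bibitem{BN} R.~H. Byrd, J.~Nocedal. A tool for the analysis of quasi-Newton methods with application to unconstrained minimization. \emph{SIAM J. Numer. Anal.} 26 (1989), 727--739.

\bibitem{BNY} R.~H. Byrd, J.~Nocedal, Y.~Yuan. Global convergence of a class of quasi-Newton methods on convex problems. \emph{SIAM J. Numer. Anal.} 24 (1987), 1171--1190.

\bibitem{DM} J.~E. Dennis, J.~J. Mor\'e. A characterization of superlinear convergence and its application to quasi-Newton methods. \emph{Math. Comp.} 28 (1974), 549--560.

\bibitem{Fletcher} R.~Fletcher. A new approach to variable metric algorithms. \emph{Comput. J.} 13 (1970), 317--322.

\bibitem{Golub} G.~H. Golub. Some modified matrix eigenvalue problems. \emph{SIAM Rev.} 15 (1973), 318--334.

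\bibitem{JJMexact} Q.~Jin, R.~Jiang, A.~Mokhtari. Non-asymptotic global convergence rates of BFGS with exact line search. arXiv:2404.01267.

\bibitem{JJMwolfe} Q.~Jin, R.~Jiang, A.~Mokhtari. Non-asymptotic global convergence analysis of BFGS with the Armijo--Wolfe line search. \emph{Advances in Neural Information Processing Systems}, 2024.

\bibitem{JKRM} Q.~Jin, A.~Koppel, K.~Rajawat, A.~Mokhtari. Sharpened quasi-Newton methods: faster superlinear rate and larger local convergence neighborhood. arXiv:2202.10538.

\bibitem{JM} Q.~Jin, A.~Mokhtari. Non-asymptotic superlinear convergence of standard quasi-Newton methods. \emph{Math. Program.} 200 (2023), 425--473.

\bibitem{LYZ} D.~Lin, H.~Ye, Z.~Zhang. Explicit convergence rates of greedy and random quasi-Newton methods. arXiv:2104.08764.

\bibitem{LLW} B.~Liu, C.~Li, Z.~Wen. The minimum Q-order of BFGS with exact line search is one. arXiv:2609.00596.

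\bibitem{NW} J.~Nocedal, S.~J. Wright. \emph{Numerical Optimization}, 2nd ed. Springer, 2006.

\bibitem{Powell} M.~J.~D. Powell. How bad are the BFGS and DFP methods when the objective function is quadratic? \emph{Math. Program.} 34 (1986), 34--47.

\bibitem{Rod} A.~Rodomanov. Global complexity analysis of BFGS. arXiv:2404.15051.

\bibitem{RNgreedy} A.~Rodomanov, Y.~Nesterov. Greedy quasi-Newton methods with explicit superlinear convergence. \emph{SIAM J. Optim.} 31 (2021), 785--811.

\bibitem{RNnew} A.~Rodomanov, Y.~Nesterov. New results on superlinear convergence of classical quasi-Newton methods. \emph{J. Optim. Theory Appl.} 188 (2021), 744--769.

\bibitem{RN} A.~Rodomanov, Y.~Nesterov. Rates of superlinear convergence for classical quasi-Newton methods. \emph{Math. Program.} 194 (2022), 159--190. arXiv:2003.09174.

\bibitem{XH} J.~Xu, J.~Hu. A counterexample to a three-step convergence bound for BFGS with exact line search. arXiv:2611.02719.

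\bibitem{Yuan} Y.~Yuan. On the least Q-order of convergence of variable metric algorithms. \emph{IMA J. Numer. Anal.} 4 (1984), 233--239.

\end{thebibliography}

\end{document}
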